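\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\title[Bases with the shift property]{Classifying the Schauder bases that have the shift property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lex}{{\rm lex}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Norm}[1]{\Big\lVert#1\Big\rVert}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

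\begin{document}
\maketitle

\begin{abstract}
We classify, up to equivalence of subsequences, the unconditional bases all of whose block subspaces are complemented, that is, the bases with the shift property. A complete invariant is an exponent $p\in[1,\infty]$ together with an element of $\ell_1(\omega_1)$, and the models are explicit spaces of Tsirelson type, their duals and Calder\'on products of these. This extends Zippin's characterisation of $c_0$ and $\ell_p$.
\end{abstract}

\section{The shift property and Tsirelson's space}

M. Zippin proved in 1966 \cite{zippin} that a normalised basis equivalent to all of its normalised block sequences is equivalent to the unit vector basis of $c_0$ or $\ell_p$, $1\leq p<\infty$. The space of B. S. Tsirelson \cite{tsirelson} contains none of these spaces, but its basis misses Zippin's hypothesis only narrowly. By a theorem of P. G. Casazza, W. B. Johnson and L. Tzafriri \cite{CJT}, both in that space and in its dual $T$ \cite{FJ},
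\begin{quote}
{\em the equivalence class of a normalised block sequence depends only on where the blocks are located.}
\end{quote}
We shall see that this property is also rigid. It forces a subsequence of the basis to be assembled from $\ell_p$ and Tsirelson spaces.

To be precise, a normalised unconditional basis $(e_n)$ has the {\em shift property} if there is a constant $C$ such that
\begin{equation}\label{shift}
C^{-1}\Norm{\sum_{k=1}^m\norm{x_k}e_{n_k}}\leq\Norm{\sum_{k=1}^mx_k}\leq C\Norm{\sum_{k=1}^m\norm{x_k}e_{n_k}}
\end{equation}
whenever $I_1<\ldots<I_m$ are intervals, $\supp x_k\subseteq I_k$ and $n_k\in I_k$. The property, also known as block stability, was studied by N. J. Kalton \cite{kalton93} and by Casazza and Kalton \cite{CK}. It is equivalent to every normalised block sequence $(x_n)$ being equivalent to $(x_{n+1})$, and also to every block subspace being complemented. The latter goes back to J. Lindenstrauss and Tzafriri \cite{LT}; see \cite[Theorem 1]{rosendal}. Using methods of E. Odell and T. Schlumprecht \cite{trees}, C. Rosendal described the reflexive subspaces of spaces with such a basis.

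\begin{thm}[Rosendal \cite{rosendal}]\label{ros}
If every normalised weakly null tree in a separable reflexive space $E$ has a branch $(x_i)$ with $(x_{2i-1})\sim(x_{2i})$, then $E$ embeds into a reflexive space with a basis having the shift property.
\end{thm}

He also asked for a dichotomy characterising the spaces that contain a basic sequence with the shift property \cite[Problem 4]{rosendal}. Both matters lead to the question of what these bases are. The closest result we know of is due to J. L\'opez-Abad and A. Manoussakis \cite{LM}. They showed that the mixed Tsirelson spaces built from finitely many compact hereditary families, not all of finite index, are classified up to equivalence of subsequences by one ordinal and one real number. There the form of the norm is given in advance. We assume only \eqref{shift}, and a much larger list emerges.

Let us describe it. Recall the Schreier families $\cS_\xi$, $\xi<\omega_1$, of \cite{AA}. The family $\cS_0$ consists of the subsets of $\N$ with at most one element, and $A\in\cS_{\xi+1}$ if $A$ is a union of at most $\min A$ successive members of $\cS_\xi$. For limit $\xi$, a sequence $\xi_n\nearrow\xi$ is fixed and $A\in\cS_\xi$ if $A\in\cS_{\xi_n}$ for some $n\leq\min A$. Let $N_\xi(A)$ be the least number of successive members of $\cS_\xi$ whose union is $A$, and set
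$$
f_c(A)=\sum_{\xi<\omega_1}c(\xi)N_\xi(A)\qquad\text{for } c\in\ell_1(\omega_1).
$$
We write $c\geq_\lex0$ if $c=0$ or the first non-zero coordinate of $c$ is positive.

Put $K_n=2^{n^3}$ for $n\geq 0$. From now on, a {\em tree} is a finite non-empty set $U\subseteq\N$ with the following recursive structure. Its root is $n=\min U$, and $U\setminus\{n\}$ is divided into at most $K_n$ successive trees, whose roots are the children of $n$. The {\em address} $A_U(i)$ of a vertex $i$ is the set of its proper ancestors. For $c\geq_\lex0$, let $T_c$ be the completion of $c_{00}(M_c)$ under the norm
$$
\norm{x}=\sup\Big\{\sum_{i\in U}e^{-f_c(A_U(i))}|x_i|\;:\;U\subseteq M_c\text{ is a tree}\Big\}.
$$
Here $M_c=\N$ if $c$ has no negative coordinates, and otherwise $M_c$ is the infinite set provided by Lemma \ref{monotone}. Thus $T_0=\ell_1$, while $f_c(A)=|A|\log2$ gives a subsequence of the basis of $T$ (Lemma \ref{classical}).

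Call $(p,c)\in[1,\infty]\times\ell_1(\omega_1)$ {\em admissible} if $-c\geq_\lex0$ when $p=1$ and $c\geq_\lex0$ when $p=\infty$. For admissible pairs, set
$$
X_{1,c}=T_{-c},\qquad X_{\infty,c}=T_c^*,\qquad X_{p,c}=\big(T_{pc^-}\big)^{1/p}\big(T^*_{p'c^+}\big)^{1/p'}\quad(1<p<\infty).
$$
The star denotes the closed span of the coordinate functionals, $1/p+1/p'=1$, $c^\pm$ are the positive and negative parts of $c$, and the last space is a Calder\'on product. In particular, $X_{p,0}$ is $\ell_p$, or $c_0$ if $p=\infty$. We do not distinguish a seminormalised basis from its normalisation.

\begin{thm}\label{main}
For every admissible pair $(p,c)$, the unit vector basis of $X_{p,c}$ has the shift property. Conversely, if $(e_n)$ is any basis with the shift property, then there is exactly one admissible pair $(p,c)$ such that a subsequence of $(e_n)$ is equivalent to a subsequence of the basis of $X_{p,c}$.
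\end{thm}

We call $(p,c)$ the {\em type} of the basis. The types of $T$ and $T^*$ are $(1,-\log2\cdot\one_0)$ and $(\infty,\log2\cdot\one_0)$, where $\one_0$ is the first unit vector of $\ell_1(\omega_1)$. Although the theorem speaks of subsequences, it has consequences for the whole space.

\begin{cor}\label{structure}
Suppose $X$ has a basis with the shift property and of type $(p,c)$.
\begin{enumerate}
\item $X$ is isomorphic to a sum $\big(\sum F_k\big)_{(u_k)}$ of finite-dimensional spaces with respect to a subsequence $(u_k)$ of the basis of $X_{p,c}$.
\item If $Y$ also has a basis with the shift property, then $X$ and $Y$ have isomorphic infinite-dimensional subspaces if and only if the two types agree.
\item Some subsequence of the basis is strongly asymptotic $\ell_p$, i.e., any $m$ disjointly supported normalised vectors beyond its $m$th term are equivalent to the basis of $\ell_p^m$, with a constant independent of $m$.
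\item $X$ has a minimal subspace if and only if $c=0$ or $p=\infty$.
\end{enumerate}
\end{cor}

Item (3) is a form, valid for all these bases, of the equivalence of Tsirelson spaces with their modified versions, proved in \cite{CO} and for higher orders in \cite{chu}. For the two questions from \cite{rosendal}, we get the following.

\begin{cor}\label{answer}
A Banach space contains a basic sequence with the shift property if and only if it contains a sequence equivalent to a subsequence of the basis of some $X_{p,c}$. Moreover, every space $E$ as in Theorem \ref{ros} embeds into a sum of finite-dimensional spaces with respect to such a subsequence.
\end{cor}

So the positive side of the dichotomy that Rosendal asks for is an explicit list. About the negative side we add nothing to what is derived in \cite{rosendal} from Gowers' Ramsey theorem.

We begin the proof by replacing norms with their entropy functions, a device used by T. A. Gillespie \cite{gillespie}, Kalton \cite{kalton92} and Odell and Schlumprecht \cite{distortion}. Let $\cP(M)$ be the set of finitely supported probability measures on $M\subseteq\N$, let $\cP=\cP(\N)$ and let $\one_n$ be the point mass at $n$. Write $H(\mu)=-\sum\mu_i\log\mu_i$. For a $1$-unconditional norm $X$ on $c_{00}$, set
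$$
\Phi_X(\mu)=\inf\Big\{-\int\log|x|\,d\mu\;:\;\norm x_X\leq1\Big\}.
$$
The definition gives $\Phi_{X^\theta Y^{1-\theta}}=\theta\Phi_X+(1-\theta)\Phi_Y$ and $\Phi_{\ell_p}=H/p$. By Lozanovskii's factorisation theorem, $\Phi_X+\Phi_{X^*}=H$ (see \cite{gillespie,kalton92}). If the basis is normalised, then $0\leq\Phi_X\leq H$. Also, for $x\neq0$,
\begin{equation}\label{legendre}
\log\norm x_X=\max_{\mu\in\cP}\Big(\Phi_X(\mu)+\int\log|x|\,d\mu\Big).
\end{equation}
Indeed, $\geq$ is clear. If $\norm x=1$ and $x^*$ norms $x$, then Jensen's inequality shows that equality holds at $\mu=|xx^*|$. Hence two such norms are $C$-equivalent on $c_{00}(M)$ exactly when their entropy functions differ by at most $\log C$ on $\cP(M)$. We write $s=t\pm\delta$ for $|s-t|\leq\delta$.

\begin{defi}
A function $\Psi\colon\cP\to\R$ is a {\em quasi-entropy} if, for some $\delta$,
\begin{align}
\Psi\Big(\sum t_k\mu_k\Big)&=\Psi\Big(\sum t_k\one_{n_k}\Big)+\sum t_k\Psi(\mu_k)\pm\delta,\label{chain}\\
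\Psi\big(t\mu+(1-t)\nu\big)&=t\Psi(\mu)+(1-t)\Psi(\nu)\pm\delta.\label{affine}
\end{align}
In \eqref{chain}, $I_1<\ldots<I_m$ are arbitrary intervals, $\mu_k\in\cP(I_k)$, $n_k\in I_k$ and $(t_k)$ is a probability vector. In \eqref{affine}, $\mu,\nu\in\cP$ and $0\leq t\leq1$. The least such $\delta$ is the {\em defect} of $\Psi$.
\end{defi}

The defect is a seminorm, $H$ is a quasi-entropy, and \eqref{chain} gives $|\Psi(\one_n)|\leq\delta$.

\begin{lemma}\label{dictionary}
A seminormalised $1$-unconditional basis of $X$ has the shift property if and only if $\Phi_X$ is a quasi-entropy.
\end{lemma}

\begin{proof}
The functions $\Phi_X$ and $H-\Phi_X=\Phi_{X^*}$ are concave, so \eqref{affine} holds with $\delta=\log2$. For fixed $I_k$ and $n_k$, the expression $\norm{\sum\norm{x_k}e_{n_k}}$ is a norm on the vectors supported in $\bigcup I_k$. Its entropy function at $\sum t_k\mu_k$ is $\Phi_X(\sum t_k\one_{n_k})+\sum t_k\Phi_X(\mu_k)$. So \eqref{shift} is \eqref{chain} with $\delta=\log C$.
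\end{proof}

We shall show that, on a subsequence and up to a bounded error, $\Phi_X$ has a unique expansion $H/p+\sum c(\xi)D_\xi$ in certain basic quasi-entropies $D_\xi$. The coefficients are found one at a time in Section \ref{peeling}, as growth rates along a variant of the repeated averages of \cite{AMT}. This is related to the ordinal-indexed asymptotic constants of Odell, N. Tomczak-Jaegermann and R. Wagner \cite{OTW}. The main difficulties are to show that a single growth rate controls all measures of the corresponding complexity, and that the rates are summable.

Our argument uses both inequalities in \eqref{shift}, and it leaves open the case of the one-sided shift properties of \cite{kalton93,CK}.

\begin{prob}
Suppose $(e_n)$ is unconditional and $(x_n)$ dominates $(y_n)$ whenever $x_1<y_1<x_2<y_2<\ldots$ are normalised blocks. Must $(e_n)$ have a subsequence equivalent to a subsequence of the basis of some $X_{p,c}$?
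\end{prob}

\section{Measures on trees}

Throughout, $L$ and $M$ denote infinite subsets of $\N$. A finite set $B$ is a {\em spread} of $A$ if it has the same size and its $k$th element is at least the $k$th element of $A$, for all $k$. The families $\cS_\xi$ contain the singletons and are hereditary and spreading, i.e., closed under subsets and spreads. As a tree under end-extension, $\cS_\xi$ is well-founded of rank $\omega^\xi$ \cite{AA}.

For any hereditary spreading family $\cF$ containing the singletons, define $N=N_\cF$ in the same way as $N_\xi$. It is computed by cutting $A$ from the left into {\em greedy blocks}, each as long as possible. Write $A\preceq B$ if $B$ meets $[a,a')$ for all consecutive elements $a<a'$ of $A$. The following facts are immediate.
\begin{itemize}
\item[(N1)] $N(A)+N(B)-1\leq N(A\cup B)\leq N(A)+N(B)$ if $A<B$.
\item[(N2)] $N(A)\leq N(B)$ if $A$ is a spread of a subset of $B$.
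\item[(N3)] Suppose $A\preceq B$, or that $B$ meets $(a,a']$ for all consecutive $a<a'$ in $A$. Choosing one point of $B$ in each of these intervals gives a set $B'\subseteq B$ with $N(A)-1\leq N(B')\leq N(A)$. In particular, $N(A)\leq N(B)+1$.
\end{itemize}
For (N3), note that $B'$ is a spread of $A\setminus\{\max A\}$ and $A\setminus\{\min A\}$ is a spread of $B'$.

Put $\cS_\xi^{(k)}=\{A:N_\xi(A)\leq k\}$ and $\cS_\xi(t)=\{A>t:\{t\}\cup A\in\cS_\xi\}$. A statement holds for {\em all thin sets} if there is a function $\kappa$ such that it holds for all $\{m_1<m_2<\ldots\}$ with $m_1\geq\kappa(0)$ and $m_{j+1}\geq\kappa(m_j)$.
\begin{itemize}
\item[(S1)] If $\zeta<\xi$, every $A\in\cS_\zeta^{(k)}$ with $\min A$ large enough belongs to $\cS_\xi$.
\item[(S2)] If $\xi\geq1$ and $t\in\N$, then $\cS_\xi(t)\subseteq\cS_\zeta^{(k)}$ for some $\zeta<\xi$ and some $k$.
\item[(S3)] Given $\zeta<\xi$ and $k$, all thin sets $M$ have the following property. If $x\in M$ and $x<A\subseteq M$ is a union of at most $k$ successive members of $\cS_\xi(x)\cup\cS_\zeta$, then $A\in\cS_\xi$.
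\end{itemize}
Here (S1) is a standard induction on $\xi$, (S2) follows from the definition and (S1), and (S3) follows from the first two.

We shall also use the following {\em thinning principle}. Let $c\in\ell_1(\omega_1)$, and suppose that for each $\eta\in\supp c$ we have a condition satisfied by all thin sets. Then there are $M$ and integers $s_\eta$ with $\sum|c(\eta)|s_\eta<\infty$ such that $M$ without its first $s_\eta$ elements satisfies the $\eta$th condition. To see this, let $s_\eta$ tend to infinity slowly enough along the countable set $\supp c$. Each element of $M$ is then subject to only finitely many lower bounds.

\begin{defi}
A tree $V$ is {\em fine} for $\mu\in\cP$ if $\supp\mu\subseteq V$ and, whenever $v$ is a child of $n$, the proper descendants of $v$ have total mass at most $1/K_n$.
\end{defi}

There is a fine tree $V_\mu$ with vertex set $\supp\mu$. Namely, after removing the root $n$, cut what remains from the left into maximal sets $G$ with $\mu(G\setminus\{\min G\})\leq1/K_n$, and repeat inside each $G$. If there are $k$ such sets, maximality produces $k-1$ disjoint sets of mass $>1/K_n$, so $k\leq K_n$. We define
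$$
D_\xi(\mu)=\int N_\xi\big(A_{V_\mu}(i)\big)\,d\mu(i),\qquad c\cdot D=\sum_\xi c(\xi)D_\xi .
$$

\begin{lemma}\label{comparison}
Let $V$ be fine for $\mu$ and let $Q_a\subseteq\N$ satisfy $|Q_a|\leq2a^2K_{a-1}$ for $a\in\N$. Then there is $r\colon\supp\mu\to\N\cup\{0\}$ such that $Q_a\cap[a',i]=\emptyset$ whenever $a<a'$ are consecutive in $A_V(i)$ and $a>r(i)$. Moreover, $\int e^{\lambda r}d\mu\leq C_\lambda$ for every $\lambda>0$, where $C_\lambda$ depends only on $\lambda$.
\end{lemma}

\begin{proof}
Let $r(i)$ be the largest $a$ for which the conclusion fails, or $0$ if there is none. If $r(i)=a$ and $q\in Q_a\cap[a',i]$, then one of $q$, $q-1$ is a number $s$ with $a'\leq s<i$. By fineness, $\mu((s,i])\leq1/K_a$. For fixed $s$, the set of $i>s$ satisfying this inequality has mass at most $1/K_a$. So $\mu(r=a)\leq2|Q_a|/K_a\leq4a^22^{-3a(a-1)}$.
\end{proof}

For a tree $U$, let $Q_a(U)$ consist of the root and the children of all vertices less than $a$. Then $|Q_a(U)|\leq aK_{a-1}$, and
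\begin{equation}\label{first}
\text{if $j\in U$ and $j\geq a$, the first element $\geq a$ of $A_U(j)\cup\{j\}$ lies in $Q_a(U)$.}
\end{equation}
So, if $Q_a\supseteq Q_a(U)$ in Lemma \ref{comparison}, we obtain
\begin{equation}\label{optimal}
A_V(i)\cap(r(i),\infty)\preceq A_U(i)\qquad\text{for } i\in U\cap\supp\mu,
\end{equation}
and hence $N_\xi(A_V(i))\leq N_\xi(A_U(i))+r(i)+1$.

\begin{prop}\label{D}
There is an absolute constant $C_0$ such that, for all $\xi<\omega_1$,
\begin{enumerate}
\item $D_\xi(\mu)\leq\int N_\xi(A_U(i))\,d\mu(i)+C_0$ for every tree $U\supseteq\supp\mu$, and $D_\xi(\mu)=\int N_\xi(A_U(i))\,d\mu(i)\pm C_0$ if $U$ is fine for $\mu$,
\item $D_\xi(\mu)=\sum t_jD_\xi(\mu_j)\pm C_0$ whenever $\mu=\sum_{j=1}^mt_j\mu_j$ is a convex combination with $m\leq2\min\supp\mu$,
\item $D_\xi$ is a quasi-entropy of defect at most $C_0$.
\end{enumerate}
\end{prop}

\begin{proof}
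Item (1) follows by integrating \eqref{optimal}. In (2), we may assume that all $t_j>0$. The inequality $\sum t_jD_\xi(\mu_j)\leq D_\xi(\mu)+C_0$ is (1) with $U=V_\mu$. For the other one, use \eqref{optimal} with $V=V_\mu$ and $Q_a=\bigcup_jQ_a(V_{\mu_j})$ for $a\geq\min\supp\mu$. This also proves \eqref{affine}.

It suffices to prove \eqref{chain} for $n_k=\min I_k$. The general case then follows by applying this case once more, to point masses. Let $\mu=\sum t_k\mu_k$ and $\bar\mu=\sum t_k\one_{n_k}$, and write $V,\bar V,V_k$ for $V_\mu,V_{\bar\mu},V_{\mu_k}$. For $i\in\supp\mu_k$, put
$$
A^-=A_V(i)\setminus I_k,\quad A^+=A_V(i)\cap I_k,\quad\bar A=A_{\bar V}(n_k),\quad A_k=A_{V_k}(i).
$$
We apply Lemma \ref{comparison} four times. Each time, $a<a'$ are consecutive elements exceeding $r$ of the set on the left of $\preceq$.

(a) Use $V$ and $Q_a=Q_a(\bar V)$. By \eqref{first}, the first element $\geq a$ of $\bar A\cup\{n_k\}$ lies in $Q_a$. It is at most $i$ and therefore less than $a'$. So $A^-\cap(r,\infty)\preceq\bar A$.

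(b) Use $\bar V$ and $Q_a=\{n_l:I_l\cap Q_a(V)\neq\emptyset\}$. The first element $b\geq a$ of $A_V(i)\cup\{i\}$ lies in some $I_l$ with $n_l\in Q_a$ and $n_l\leq n_k$. Thus $n_l<a'$. Since $a'$ is the left end of one of the intervals, $b<a'$. So $\bar A\cap(r,\infty)\preceq A^-$.

(c) Use $V$ and $Q_a=\bigcup_{n_l\leq a}Q_a(V_l)$. For $a\in I_k$ this contains $Q_a(V_k)$, so \eqref{first} gives $A^+\cap(r,\infty)\preceq A_k$.

(d) Use $V_k$, $\mu_k$ and $Q_a=Q_a(V)$. This gives $A_k\cap(r,\infty)\preceq A^+$.

By (N1) and (N3), $|N_\xi(A_V(i))-N_\xi(\bar A)-N_\xi(A_k)|$ is at most $3$ plus the sum of the four values of $r$. Integrating yields \eqref{chain}.
\end{proof}

\section{Building the models}

\begin{lemma}\label{monotone}
If $c\geq_\lex0$, there are an infinite set $M_c$ and a constant $C$ such that $f_c(A')\leq f_c(A)+C$ whenever $A'\preceq A$ are subsets of $M_c$. If $c$ has no negative coordinates, we may take $M_c=\N$.
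\end{lemma}

\begin{proof}
The last statement is (N3). In general, let $\xi$ be least with $c(\xi)\neq0$ and put $b(\eta)=c(\xi+\eta)$, so that $b(0)>0$. Fix an integer $k\geq\norm b_1/b(0)$. Let $A^\sharp$ be the set of minima of the greedy $\cS_\xi$-blocks of $A$, so that $N_0(A^\sharp)=N_\xi(A)$. We make two observations for a fixed $\eta\geq1$.

First, let $\cG=\cS_\eta[\cS_\xi]$ be the family of unions of successive members of $\cS_\xi$ whose minima form a member of $\cS_\eta$. Clearly $N_\cG(A)\leq N_\eta(A^\sharp)$. The set of minima of any decomposition of $A$ into successive members of $\cS_\xi$ meets $(a,a']$ for consecutive $a<a'$ in $A^\sharp$. So (N3) gives $N_\eta(A^\sharp)\leq N_\cG(A)+1$. By \cite[Proposition 3.2]{OTW}, there are increasing maps $\sigma,\tau\colon\N\to\N$ taking members of $\cG$ to members of $\cS_{\xi+\eta}$ and members of $\cS_{\xi+\eta}$ to members of $\cG$, respectively. If $A$ lies in a thin set, then $A\setminus\{\min A\}$ is a spread of both $\sigma(A\setminus\{\max A\})$ and $\tau(A\setminus\{\max A\})$. In that case, $N_\cG(A)=N_{\xi+\eta}(A)\pm1$.

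Secondly, for subsets $E'\subseteq E$ of a thin set $M$, we claim that
$$
0\leq N_\eta(E)-N_\eta(E')\leq|E\setminus E'|/k+2 .
$$
Let $y<y'$ be consecutive minima of greedy $\cS_\eta$-blocks of $E$, with $y>\min E$. Suppose that $[y,y')$ contains at most $k$ points of $E\setminus E'$ and no minimum of a greedy block of $E'$. Then $E'\cap[y,y')\in\cS_\eta(x)$, where $x$ is the predecessor of $y$ in $M$. So $E\cap[y,y']$ is a union of at most $2k+2$ successive members of $\cS_\eta(x)\cup\cS_0$. By (S3) it belongs to $\cS_\eta$, which is absurd. The claim follows by counting the intervals $[y,y')$.

Deleting $s$ points from the beginning of a set changes each $N_\cF$ by at most $s$. So the thinning principle gives $M_c$ and $C'$ such that, for subsets of $M_c$,
$$
f_c(A)=f_b(A^\sharp)\pm C'\qquad\text{and}\qquad f_b(E')\leq f_b(E)+C'\ \text{ if }E'\subseteq E.
$$
In the second estimate, the term $b(0)|E\setminus E'|$ absorbs $\norm b_1|E\setminus E'|/k$. Now suppose $A'\preceq A$. By (N3), at a cost of $\norm c_1$, we may assume $A'\subseteq A$. Then $A^\sharp$ meets $(a,a']$ for consecutive $a<a'$ in $(A')^\sharp$. At the same cost, we may therefore replace $(A')^\sharp$ by a subset of $A^\sharp$, and the two estimates finish the proof.
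\end{proof}

Taking $A'=\emptyset$, we see that $f_c$ is bounded below on subsets of $M_c$. So the unit vectors are seminormalised in $T_c$.

\begin{prop}\label{models}
If $(p,c)$ is admissible, then $\Phi_{X_{p,c}}-H/p-c\cdot D$ is bounded on the measures carried by the index set of the basis of $X_{p,c}$. In particular, this basis has the shift property.
\end{prop}

\begin{proof}
By the rules for duals and Calder\'on products, it suffices to show that $\Phi_{T_c}-(H-c\cdot D)$ is bounded on $\cP(M_c)$ for $c\geq_\lex0$. Fix $\mu\in\cP(M_c)$ and set $y_i=\mu_i\exp f_c(A_{V_\mu}(i))$ on $\supp\mu$, so that $-\int\log y\,d\mu=H(\mu)-c\cdot D(\mu)$. If $\norm x\leq1$, then
$$
\int\log\frac{|x|}{y}\,d\mu\leq\log\sum_{i\in V_\mu}e^{-f_c(A_{V_\mu}(i))}|x_i|\leq0 .
$$
Thus $\Phi_{T_c}(\mu)\geq H(\mu)-c\cdot D(\mu)$. On the other hand, for any tree $U\subseteq M_c$, \eqref{optimal} and Lemma \ref{monotone} give
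$$
\sum_{i\in U}e^{-f_c(A_U(i))}y_i\leq\int e^{C+\norm c_1r}\,d\mu\leq e^CC_{\norm c_1}.
$$
So $\norm y$ is bounded independently of $\mu$, which gives the opposite inequality up to a constant. The last statement follows from Proposition \ref{D} and Lemma \ref{dictionary}.
\end{proof}

\begin{lemma}\label{classical}
For $c=\log2\cdot\one_0$, the basis of $T_c$ is equivalent to the subsequence $(t_{K_n})$ of the basis of $T$.
\end{lemma}

\begin{proof}
The norm of $T$ is induced by the least set $W$ that contains all $\pm t_n^*$ and contains $\frac12(\phi_1+\ldots+\phi_k)$ whenever $k\leq\phi_1<\ldots<\phi_k$ belong to it. This set is closed under restrictions. Suppose $\phi=\frac12\sum_{j\leq k}\phi_j\in W$ is supported on the numbers $K_i$ and begins at $K_n$. Then $k\leq K_n$. Delete the first coordinate of $\phi_1$, apply induction on the size of the support to the resulting functionals, and attach the trees so obtained to the root $n$. This yields a tree $U$ with $|\phi(t_{K_i})|\leq2^{-|A_U(i)|}$ on the support of $\phi$. Conversely, for any tree $U$, induction shows that $\sum_{i\in U}2^{-|A_U(i)|-1}t^*_{K_i+1}\in W$. Hence
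$$
\Norm{\sum x_nt_{K_n}}\leq\norm x_{T_c}\leq2\Norm{\sum x_nt_{K_n+1}},
$$
and $(t_{K_n})\sim(t_{K_n+1})$ because $T$ has the shift property \cite{CJT}.
\end{proof}

\section{Peeling off one level}\label{peeling}

In this section, $\Psi$ is a quasi-entropy and $\delta$ is its defect. An {\em $\cF$-tree} is a tree all of whose addresses belong to $\cF$. Let $\cP(\cF,M)$ be the set of probability measures carried by the leaves of some $\cF$-tree contained in $M$.

Suppose $W$ is a set of pairwise incomparable vertices of a tree that meets every branch. We can {\em cut} the tree at $W$ into a top tree with leaves $W$ and the subtrees rooted at the $w\in W$. Apply \eqref{chain} with the roots $w$ as the points $n_k$. It says that the value of $\Psi$ at a measure on the leaves is, up to $\delta$, its value at the induced measure on $W$ plus the average of its values at the conditional measures on the subtrees.

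Also, if $n_1\leq m_1<n_2\leq m_2<\ldots$, then moving the mass at each $n_j$ to $m_j$ changes $\Psi$ by at most $2\delta$. If $\cF$ is spreading, this move takes $\cF$-trees to $\cF$-trees. We obtain the following {\em transfer principle}. If $|\Psi|\leq B$ on $\cP(\cF,M)$, then every $L$ has an infinite subset $L'$ with $|\Psi|\leq B+2\delta$ on $\cP(\cF,L')$. The same holds for $\cP(M)$.

\begin{defi}
$\cQ_\xi$ is the set of quasi-entropies that are bounded on $\cP(\cS_\xi,M)$ for some $M$.
\end{defi}

By transfer, $\cQ_\xi$ is a vector space, and by (S1) it decreases with $\xi$.

\begin{lemma}\label{levels}
\begin{enumerate}
\item If $c\in\ell_1(\omega_1)$ vanishes below $\xi$, then $c\cdot D\in\cQ_\xi$.
\item If $\Psi\in\cQ_{\xi+1}$, then $|\Psi|\leq\delta+1$ on $\cP(\cS_\xi,M)$ for some $M$.
\item Suppose $\Psi\in\cQ_0$ and that there is $B$ such that, for every $m$, we have $|\Psi|\leq B$ on $\cP(\cS_\xi(m),M)$ for some $M$. Then $\Psi\in\cQ_\xi$.
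\item If $\lambda<\omega_1$ is a limit and $\Psi\in\cQ_\xi$ for all $\xi<\lambda$, then $\Psi\in\cQ_\lambda$.
\item If $\Psi\in\cQ_\xi$ for all $\xi<\omega_1$, then $\Psi$ is bounded on some $\cP(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (S1) and the thinning principle, there is $M$ such that $N_\eta(A)\leq s_\eta+1$ for $\eta\in\supp c$ and $A\in\cS_\xi$, $A\subseteq M$. Now use Proposition \ref{D}(1).

(2) Let $\Psi$ be bounded on $\cP(\cS_{\xi+1},L)$. Suppose that, for every $M\subseteq L$, $\Psi$ exceeds $\delta+1$ somewhere on $\cP(\cS_\xi,M)$. We show by induction on $k$ that, for every $M\subseteq L$, it exceeds $k$ somewhere on $\cP(\cS_\xi^{(k)},M)$. Given this for $k$, choose $M'\subseteq M$ so that the gap following each $w\in M'$ contains an $\cS_\xi^{(k)}$-tree in $M$ carrying a measure with $\Psi>k$. Take an $\cS_\xi$-tree in $M'$ carrying a measure with $\Psi>\delta+1$, and replace each leaf $w$ by the tree in the gap following it. By \eqref{chain}, the composite measure has $\Psi>k+1$. As $\cS_\xi^{(k)}$-trees beyond $k$ are $\cS_{\xi+1}$-trees, this contradicts the choice of $L$. So $\Psi\leq\delta+1$ on $\cP(\cS_\xi,M)$ for some $M\subseteq L$. Repeat the argument for $-\Psi$ inside $M$.

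(3) By transfer and diagonalisation, we find $M$ such that $\Psi$ is bounded on $\cP(\cS_0,M)$ and $|\Psi|\leq B+2\delta$ on $\cP(\cS_\xi(m),M\cap(m,\infty))$ for all $m\in M$. Cut an $\cS_\xi$-tree in $M$ at the children of its root $m$. The top is an $\cS_0$-tree and the subtrees are $\cS_\xi(m)$-trees.

(4) By (S2) and (S1), all members of $\cS_\lambda(m)$ that lie far enough out belong to a single $\cS_\zeta$ with $\zeta<\lambda$. So, by (2), we can apply (3) with $B=\delta+1$.

(5) Let $\cG$ be the hereditary family of finite sets $F$ with $|\Psi|\leq\delta+1$ on $\cP(F)$. Given $\xi$, take $M=\{m_1<m_2<\ldots\}$ as in (2). For $A\in\cS_\xi$, the set $\{m_{2j}:j\in A\}$ is the set of leaves of a comb with spine $\{m_{2j-1}:j\in A\}\in\cS_\xi$, so it belongs to $\cG$. Thus $\cG$, ordered by end-extension, contains a copy of every $\cS_\xi$. It cannot have countable rank, so it has an infinite branch.
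\end{proof}

A {\em front} on $M$ is a family $\cB$ of non-empty finite subsets of $M$ such that every infinite subset of $M$ has exactly one initial segment in $\cB$. By the theorem of Nash-Williams \cite{NW}, a bounded real function on a front varies by at most $\eps$ on the members contained in a suitable infinite subset of $M$.

A tree $V$ is {\em $\cB$-full} if every vertex $v$ that is not a leaf has exactly $K_v$ children, and $A_V(v)\cup\{v\}\in\cB$ for every leaf $v$. Let $\pi_V$ give each leaf $v$ the mass $\prod_{a\in A_V(v)}K_a^{-1}$. Then $V$ is fine for $\pi_V$. Every $L\subseteq M$ {\em generates} a unique $\cB$-full tree whose vertex set is an initial segment of $L$. One places the elements of $L$ successively, in depth-first order, and the process stops by K\"onig's lemma. So the $\cB$-full trees themselves form a front.

For fixed $\xi$, let $\cB_n$ be the front of sets $E$ with $N_\xi(E)=n+1$ and $N_\xi(E\setminus\{\max E\})=n$. A $\cB_n$-full tree $V$ is an $\cS_\xi^{(n)}$-tree, and Proposition \ref{D}(1) gives
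\begin{equation}\label{slope}
D_\xi(\pi_V)=n\pm C_0 .
\end{equation}

\begin{prop}\label{step}
If $\Psi\in\cQ_\xi$, there is $s\in\R$ with $\Psi-sD_\xi\in\cQ_{\xi+1}$.
\end{prop}

\begin{proof}
Let $|\Psi|\leq B$ on $\cP(\cS_\xi,M_0)$. Call a vertex $v$ of a tree {\em principal of generation $k$} if it begins the $(k+1)$st greedy $\cS_\xi$-block of the branch leading to it. Cutting at the principal vertices of generation $1$ and the leaves that precede that generation, we find by induction that
\begin{equation}\label{crude}
|\Psi|\leq n(B+\delta)\quad\text{on }\cP(\cS_\xi^{(n)},M_0).
\end{equation}
Choose $M_0\supseteq M_1\supseteq\ldots$ and numbers $\alpha_n$ with $\Psi(\pi_V)=\alpha_n\pm1$ for all $\cB_n$-full $V\subseteq M_n$. Cutting a $\cB_{n+k}$-full tree at generation $n$ leaves a $\cB_n$-full top and $\cB_k$-full subtrees. So $\alpha_{n+k}=\alpha_n+\alpha_k\pm(\delta+3)$. It follows that $s=\lim\alpha_n/n$ exists and $\alpha_n=sn\pm(\delta+3)$.

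Replace $\Psi$ by $\Psi-sD_\xi$ and adjust $B$ and $\delta$. Then $|\Psi|\leq B$ on $\cP(\cS_\xi,M_0)$, \eqref{crude} still holds, and by \eqref{slope},
\begin{equation}\label{flat}
|\Psi(\pi_V)|\leq B\quad\text{for all $\cB_k$-full $V\subseteq M_n$ with $k\leq n$}.
\end{equation}
Fix $n\geq2$. We shall find $M'$ with $|\Psi|\leq6B+7\delta$ on $\cP(\cS_\xi^{(n)},M')$. As $\cS_{\xi+1}(n)\subseteq\cS_\xi^{(n)}$ and the bound is independent of $n$, Lemma \ref{levels}(3) will then finish the proof. Let $M$ be a tail of $M_n$ with $\min M\geq n$ and $\sum_{a\geq\min M}aK_{a-1}/K_a\leq1/n$.

\medskip
\noindent{\em Claim 1. If $V\subseteq M$ is $\cB_n$-full and $I$ is an interval with $\pi_V(I)>0$, then $|\Psi(\pi_V(\,\cdot\,|I))|\leq3B+2\delta$.}

We may assume that some leaf is outside $I$. Let $W$ be the set of principal vertices that are closest to the root subject to having all their leaves in $I$. Note that the leaves of $V$ are principal. The conditional measure is an average of the measures $\pi_{V_w}$ of the subtrees at $w\in W$, and \eqref{flat} applies to these. So it suffices to show that $|\Psi(\nu)|\leq2B+\delta$ for the induced measure $\nu$ on $W$.

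For $w\in W$, let $P(w)$ be its nearest principal proper ancestor. This vertex has leaves both inside and outside $I$, so it is an ancestor of the first or the last leaf in $I$. Hence $P$ takes at most $2n$ values. Each fibre of $P$ is an interval of $W$, because a principal vertex of the same generation lying between two members of a fibre also has all its leaves in $I$ and the same nearest principal ancestor. Each fibre consists of leaves of the $\cS_\xi$-tree running from $P(w)$ to the next generation. Finally, at most $2n$ points of $W$ are the leaves of an $\cS_0$-tree with root $\min V$. The bound for $\Psi(\nu)$ now follows from \eqref{chain}, applied to the fibres.

\medskip
For $m\in M$, consider the finitely many $\cB_n$-full trees generated by the sets $E\cup(M\cap[m,\infty))$ with $E\subseteq M\cap[1,m)$. Choose $M'\subseteq M$ so that, for each $m\in M'$, its successor $m^+$ in $M'$ exceeds all their vertices.

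Let $\mu$ be carried by the leaves of an $\cS_\xi^{(n)}$-tree $U\subseteq M'$. Let $h\colon[0,1)\to\supp\mu$ be the non-decreasing right-continuous function with distribution $\mu$. We construct a $\cB_n$-full tree $V\subseteq M$ in depth-first order and attach a half-open interval to each vertex. The root gets $[0,1)$, and the interval of a vertex $v$ that is not a leaf is cut into $K_v$ equal parts for its children. When the turn of the vertex with interval $J$ comes, we let it be the least element of $M$ that is at least $h(\min J)$ and exceeds all earlier vertices.

The points $\min J$ are non-decreasing along the construction. So, by induction on $m$ and the choice of $M'$, the vertices with $h(\min J)=m$ form an initial segment of $M\cap[m,\infty)$ and lie in $[m,m^+)$. Define $\mu'(m)=\pi_V([m,m^+))$ for $m\in M'$. By \eqref{chain}, \eqref{flat} and Claim 1,
$$
|\Psi(\mu')|\leq4B+3\delta .
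$$
Moreover, $\mu'$ is the distribution of $h'(u)=h(\min J_u)$, where $J_u$ is the interval of a leaf and contains $u$.

\medskip
\noindent{\em Claim 2. $h'=h$ outside a set of measure at most $1/n$.}

Call a child of $a\in V$ {\em bad} if the interior of its interval contains a point $\mu([1,q))$ with $q\in Q_a(U)$. The intervals of the bad children of $a$ have total length at most $aK_{a-1}/K_a$. So it suffices to consider a point $u$ lying in no bad interval. Let $b_0<\ldots<b_l=h(u)$ be the branch of $U$ ending at $h(u)$. Let $a_0<a_1<\ldots$ be the vertices of $V$ whose intervals $J_0\supseteq J_1\supseteq\ldots$ contain $u$.

We show by induction on $k\leq l$ that $a_k$ exists and $h(\min J_k)\geq b_k$. This is clear for $k=0$. Suppose it holds up to $k<l$. For $j\leq k$, the value $h(\min J_j)$ is a leaf of $U$ and $b_j$ is not, so $a_j\geq h(\min J_j)>b_j$. By (N2), $N_\xi(\{a_0,\ldots,a_k\})\leq n$, so $a_k$ is not a leaf. Since $b_k<a_k$, we have $b_{k+1}\in Q_{a_k}(U)$. Also $u\geq\mu([1,b_{k+1}))$, because $h(u)\geq b_{k+1}$. As $a_{k+1}$ is not bad, $\min J_{k+1}\geq\mu([1,b_{k+1}))$, that is, $h(\min J_{k+1})\geq b_{k+1}$. For $k=l$, we conclude that $h(u)\leq h(\min J_l)\leq h'(u)\leq h(u)$.

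\medskip
By Claim 2, $\mu=(1-t)\nu+t\nu_1$ and $\mu'=(1-t)\nu+t\nu_2$, where $t\leq1/n$ and all the measures are carried by the leaves of $U$. So \eqref{affine} and \eqref{crude} give $|\Psi(\mu)-\Psi(\mu')|\leq2\delta+2(B+\delta)$, whence $|\Psi(\mu)|\leq6B+7\delta$.
\end{proof}

\section{Counting the carries}

To iterate Proposition \ref{step} through limit ordinals, we need the coefficients to be summable.

\begin{prop}\label{summable}
Let $1\leq\xi_1<\ldots<\xi_r<\omega_1$. If $\Psi$ is a quasi-entropy of defect $\delta$ and $\Psi-\sum_{j=1}^rc_jD_{\xi_j}\in\cQ_{\xi_r+1}$, then $\sum_{j=1}^r|c_j|\leq4\delta$.
\end{prop}

By (N1), each $N_\xi$ may or may not lose $1$ when two sets are concatenated, much like a carry in addition. We shall prescribe these losses independently at the levels $\xi_j$, using pieces that $\Psi$ cannot tell apart.

Put $\xi_0=0$. Fix $M$ such that $\Psi-\sum c_jD_{\xi_j}$ is bounded on $\cP(\cS_{\xi_r+1},M)$ and (S3) holds with $k=4$ for each pair $\xi_{j-1}<\xi_j$. For an infinite set $Z\subseteq M$ and $x\in Z$, let $g_j(x)$ be the least $y\in Z$ with $Z\cap[x,y]\notin\cS_{\xi_j}$. Thus $g_j$ is non-decreasing, $g_0(x)=x^+$ is the successor of $x$ in $Z$, and the iterates of $x$ under $g_j$ are the minima of the greedy blocks of $Z\cap[x,\infty)$. If $x<y$, then $Z\cap[y,g_j(x))\in\cS_{\xi_j}(x)$, so (S3) yields
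\begin{equation}\label{expand}
g_j(y)\geq g_{j-1}^2(g_j(x))\qquad(j\geq1).
\end{equation}
In particular, $g_j$ is strictly increasing.

Let $x_0=\min Z$ and suppose we are given {\em parameters} $t_1,\ldots,t_r\in M$ less than $x_0$. Let $w_j$ be the least element of $Z$ with $Z\cap[x_0,w_j]\notin\cS_{\xi_j}(t_j)$. By (S3),
\begin{equation}\label{short}
w_j^+<g_j(x_0)\qquad\text{and}\qquad g_{j-1}(x_0)\leq g_j(x_0).
\end{equation}
Define the {\em end point} $e$ to be the least element of $Z$ that, for every $j$, belongs to one of the windows
$$
W_{j,q}=\big(g_j^q(w_j),\,g_j^q(w_j^+)\big],\qquad q\geq1 .
$$
To see that $e$ exists, let $j\geq2$ and $z=g_j^q(w_j)$. By \eqref{expand}, $W_{j,q}\supseteq(z,g_{j-1}^2(z)]$, and by \eqref{short}, $w_{j-1}<z$. If $q'$ is least with $g_{j-1}^{q'}(w_{j-1})>z$, then
$$
g_{j-1}^{q'}(w_{j-1}^+)\leq g_{j-1}^{q'+1}(w_{j-1})\leq g_{j-1}^2(z),
$$
so $W_{j-1,q'}\subseteq W_{j,q}$. Descending from $W_{r,1}$, we reach a window $W_{1,q}$, which meets $Z$. This also shows that $e\leq g_r^2(x_0)$, so that $N_{\xi_r}(Z\cap[x_0,e))\leq2$. Whether a point $y$ lies in one of the windows at level $j$ depends only on $Z\cap[1,y]$. So the sets $Z\cap[x_0,e]$ form a front $\cB(t_1,\ldots,t_r)$ on the part of $M$ above the parameters.

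Now cut $Z$ into consecutive pieces $A_k=Z\cap[x_k,x_{k+1})$, where $x_{k+1}$ is the end point determined by $Z\cap[x_k,\infty)$ and some parameters $t_j(k)$. Say that the level $j$ is {\em early} if $t_j(k)$ does not depend on $k$, and {\em late} if $t_j(k)=\max A_{k-1}$ for all $k\geq1$.

\begin{lemma}\label{carry}
The difference $\sum_{k<n}N_{\xi_j}(A_k)-N_{\xi_j}(A_0\cup\ldots\cup A_{n-1})$ equals $n-1$ if $j$ is early and $0$ if $j$ is late.
\end{lemma}

\begin{proof}
Drop the index $j$, and let $w_k$ now denote the point $w$ of the $k$th piece. For some $q_k\geq1$,
$$
g^{q_k}(w_k)<x_{k+1}\leq g^{q_k}(w_k^+).
$$
If $y\in Z\cap[x_k,w_k]$, then $g^{q_k}(y)<x_{k+1}\leq g^{q_k+1}(y)$ by \eqref{short}. So the orbit of $y$ has exactly $q_k+1$ points in $A_k$. In particular, $N_\xi(A_k)=q_k+1$. We must count the points of the orbit of $x_0$ below $x_n$.

Suppose the level is late, $k\geq1$, and $x$ is the last point of this orbit below $x_k$. Then $x\leq t(k)$. If $g(x)>w_k$, then $Z\cap[x_k,w_k]$ belongs to $\cS_\xi(x)$ and hence to $\cS_\xi(t(k))$, which is false. So $g(x)\in[x_k,w_k]$, and the orbit has $q_k+1$ points in every $A_k$.

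Suppose the level is early, with parameter $t$. Put $z_0=g(x_0)$ and $z_{k+1}=g^{q_k}(z_k)$. We claim that $w_k^+<z_k\leq g(x_k)$ for all $k$. For $k=0$, this is \eqref{short}. Given it for $k$, set $x=g^{q_k-1}(w_k^+)$ and $y=g^{q_k-1}(z_k)$. Then
$$
t<x<y\leq g^{q_k}(x_k)<x_{k+1}\leq g(x).
$$
So $z_{k+1}=g(y)\leq g(x_{k+1})$. Moreover, both $Z\cap[y,x_{k+1})$ and $Z\cap[x_{k+1},w_{k+1})$ belong to $\cS_\xi(x)$. By (S3), $Z\cap[y,w_{k+1}^+]\in\cS_\xi$, that is, $z_{k+1}>w_{k+1}^+$. This proves the claim, and also shows that $z_n$ is the first point of the orbit that is $\geq x_n$. Hence the orbit has $1+\sum_{k<n}q_k$ points below $x_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{summable}]
Let $f=\sum c_jN_{\xi_j}$. For a tree $V$ that is full for some front, put
$$
R(V)=\Psi(\pi_V)-\int f(A_V(i))\,d\pi_V(i).
$$
By Proposition \ref{D}(1) and the choice of $M$, $R$ is bounded on those $V\subseteq M$ that are $\cS_{\xi_r+1}$-trees.

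Fix $I\subseteq\{1,\ldots,r\}$ and $\eps>0$. For $t\in M$ with $t>\min M$, let $\cB(t)$ be the front with parameters $t_j=t$ for $j\in I$ and $t_j=\min M$ otherwise. The sets $\{t\}\cup V$, where $V>t$ is $\cB(t)$-full, form a front. So there are $M'\subseteq M\setminus\{\min M\}$ and $\rho\in\R$ such that
$$
R(V)=\rho\pm\eps\quad\text{whenever $t\in M'$ and $V\subseteq M'\cap(t,\infty)$ is $\cB(t)$-full.}
$$

Let $t=\min M'$ and $n\in\N$. We consider two fronts, whose members consist of $n$ consecutive pieces followed by the last end point. In the first, every piece is determined by $\cB(t)$, so all levels are early. In the second, the first piece is determined by $\cB(t)$ and each later piece $A_k$ by $\cB(\max A_{k-1})$. Here the levels in $I$ are late and the others are early.

For either front, take a full tree $V\subseteq M'$ beyond $t$ and $2n$. Its addresses have $N_{\xi_r}\leq2n$, so $V$ is an $\cS_{\xi_r+1}$-tree and $R(V)$ is bounded independently of $n$. Cut $V$ successively at the points $x_1,\ldots,x_{n-1}$ of its branches. Each of the resulting trees is $\cB(t')$-full for some $t'\in M'$ preceding it. So $n-1$ applications of \eqref{chain} give
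$$
\Psi(\pi_V)=\int\sum_{k<n}f(A_k)\,d\pi_V+n\rho\pm n(\delta+\eps).
$$
By Lemma \ref{carry}, this says that
$$
R(V)=n\rho+(n-1)\sum_{j\text{ early}}c_j\pm n(\delta+\eps).
$$
Dividing by $n$ and letting $n\to\infty$, we get $|\rho+\sum_{j\text{ early}}c_j|\leq\delta+\eps$ for both fronts. Subtracting and letting $\eps\to0$ gives $|\sum_{j\in I}c_j|\leq2\delta$. Now take $I=\{j:c_j>0\}$ and $I=\{j:c_j<0\}$.
\end{proof}

\section{Summing over all levels}

We can now establish the expansion from which Theorem \ref{main} follows.

\begin{thm}\label{expansion}
Suppose $X$ has a normalised $1$-unconditional basis $(e_n)$ with the shift property. There is a unique pair $(p,c)\in[1,\infty]\times\ell_1(\omega_1)$ such that
$$
\Phi_X-\frac1pH-\sum_{\xi<\omega_1}c(\xi)D_\xi
$$
is bounded on $\cP(M)$ for some $M$. This pair is admissible, and $M$ can be found inside any infinite set.
\end{thm}

\begin{proof}
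By the theorem of Brunel and Sucheston \cite{BS}, there are a spreading model $(s_i)$ and a set $M$ such that, for $n\in M$, any $k\leq K_n$ vectors $e_m$ with $m\in M$ and $m>n$ are $2$-equivalent to $(s_i)_{i\leq k}$. Inequality \eqref{shift} passes to $(s_i)$, where its outer terms do not depend on the $n_k$. So, by Zippin's theorem, $(s_i)$ is equivalent to the basis of some $\ell_p$, or of $c_0$, in which case we put $p=\infty$. It follows that $\Phi_X-H/p\in\cQ_0$.

By Proposition \ref{step}, choose $c(0)$ with $\Psi_1=\Phi_X-H/p-c(0)D_0\in\cQ_1$, and let $\delta$ be the defect of $\Psi_1$. We define $c(\xi)$ for $\xi\geq1$ by recursion so that, for all countable $\lambda\geq1$,
$$
\sum_{1\leq\xi<\lambda}|c(\xi)|\leq4\delta\qquad\text{and}\qquad\Psi_\lambda=\Psi_1-\sum_{1\leq\xi<\lambda}c(\xi)D_\xi\in\cQ_\lambda .
$$

Given this for $\lambda$, Proposition \ref{step} provides $c(\lambda)$ with $\Psi_{\lambda+1}\in\cQ_{\lambda+1}$. For $\eps>0$, choose a finite set $F\subseteq[1,\lambda]$ containing $\lambda$ such that the coefficients indexed by $[1,\lambda]\setminus F$ have absolute sum less than $\eps$. The function $\Psi_{\lambda+1}+\sum_{\xi\in F}c(\xi)D_\xi$ has defect at most $\delta+C_0\eps$. Applying Proposition \ref{summable} to it gives $\sum_{\xi\in F}|c(\xi)|\leq4(\delta+C_0\eps)$. Letting $\eps\to0$, we obtain the required bound.

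If $\lambda\leq\omega_1$ is a limit, the bound on the coefficients persists, so $\Psi_\lambda$ is a well-defined quasi-entropy. For $1\leq\zeta<\lambda$, Lemma \ref{levels}(1) gives $\Psi_\lambda-\Psi_\zeta\in\cQ_\zeta$, and hence $\Psi_\lambda\in\cQ_\zeta$. For countable $\lambda$, Lemma \ref{levels}(4) shows that $\Psi_\lambda\in\cQ_\lambda$. For $\lambda=\omega_1$, Lemma \ref{levels}(5) shows that $\Psi_{\omega_1}$ is bounded on some $\cP(M)$. By transfer, $M$ can be taken inside any infinite set.

For uniqueness and admissibility, suppose that $b\in\ell_1(\omega_1)$ has first non-zero coordinate $b(\xi)>0$. By Lemma \ref{levels}(1), $b\cdot D-b(\xi)D_\xi\in\cQ_{\xi+1}$. As $\cB_n$-full trees beyond $n$ are $\cS_{\xi+1}$-trees, \eqref{slope} shows that $b\cdot D$ is unbounded above on every $\cP(M)$. Furthermore, $b\cdot D\in\cQ_0$ for all $b$, whereas $H\notin\cQ_0$. So $sH+b\cdot D$ can be bounded on some $\cP(M)$ only if $s=0$ and $b=0$, which proves uniqueness. Finally, $0\leq\Phi_X\leq H$. So $-c\cdot D$ is bounded above on $\cP(M)$ if $p=\infty$, and $c\cdot D$ is bounded above there if $p=1$. Hence $(p,c)$ is admissible.
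\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After renorming, Theorem \ref{expansion} assigns a pair $(p,c)$ to every basis with the shift property, and equivalent bases receive the same pair. If $n\mapsto m_n$ is increasing, then moving the mass at $n$ to $m_n$ changes any quasi-entropy by a bounded amount on the measures carried by a thin set. So the pair is unaffected by passing to a subsequence and re-enumerating. In the same way, Proposition \ref{models} shows that the basis of $X_{p,c}$, which has the shift property, receives the pair $(p,c)$.

Thus two bases with equivalent subsequences receive the same pair. Conversely, if two bases receive the same pair, there is a single $M$ such that their entropy functions differ by a bounded amount on $\cP(M)$. By \eqref{legendre}, their subsequences indexed by $M$ are equivalent.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{structure} and \ref{answer}]
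(1) If $(e_{m_k})\sim(u_k)$, put $m_0=0$ and $F_k=[e_n:m_{k-1}<n\leq m_k]$, and apply \eqref{shift}.

(2) By \eqref{shift}, a normalised block sequence is equivalent to a subsequence of the basis, so it has the same type. By the usual gliding hump argument, two spaces with bases have isomorphic infinite-dimensional subspaces exactly when they have equivalent normalised block sequences.

(3) Let $M$ be as in Theorem \ref{expansion} and let $x_1,\ldots,x_m$ be disjointly supported in $M\cap[m,\infty)$. If $\mu=\sum t_j\mu_j$ with $\mu_j\in\cP(\supp x_j)$, then Proposition \ref{D}(2) gives $\Phi_X(\mu)=H(t)/p+\sum t_j\Phi_X(\mu_j)\pm C$, with $C$ independent of $m$. By \eqref{legendre}, $\norm{\sum x_j}$ is within a factor $e^C$ of the $\ell_p$-norm of $(\norm{x_j})_{j\leq m}$.

(4) If $c=0$, then $X$ contains $\ell_p$ or $c_0$. If $p=\infty$, then by (3) and James' non-distortion argument every infinite-dimensional subspace of $X$ contains all the spaces $\ell_\infty^m$ with constant $2$. So $X$ is locally minimal, and a locally minimal space whose basis has the shift property is minimal \cite[Proposition 6.7]{FR}. Conversely, suppose $p<\infty$ and $X$ has a minimal subspace. By (3), applied to a block sequence, it has a minimal subspace with a strongly asymptotic $\ell_p$ basis. Such a space embeds into $\ell_p$ by \cite{DFKO}. So $X$ contains $\ell_p$, and $c=0$ by (2).

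The first part of Corollary \ref{answer} is immediate from Theorem \ref{main}, since the shift property passes to subsequences. The second part follows from Theorem \ref{ros} and (1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} D. E. Alspach and S. A. Argyros, {\em Complexity of weakly null sequences}, Dissertationes Math. 321 (1992).

\bibitem{AMT} S. A. Argyros, S. Mercourakis and A. Tsarpalias, {\em Convex unconditionality and summability of weakly null sequences}, Israel J. Math. 107 (1998), 157--193.

\bibitem{BS} A. Brunel and L. Sucheston, {\em On $B$-convex Banach spaces}, Math. Systems Theory 7 (1974), 294--299.

\bibitem{CJT} P. G. Casazza, W. B. Johnson and L. Tzafriri, {\em On Tsirelson's space}, Israel J. Math. 47 (1984), 81--98.

\bibitem{CK} P. G. Casazza and N. J. Kalton, {\em Unconditional bases and unconditional finite-dimensional decompositions in Banach spaces}, Israel J. Math. 95 (1996), 349--373.

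\bibitem{CO} P. G. Casazza and E. Odell, {\em Tsirelson's space and minimal subspaces}, Longhorn Notes, University of Texas (1982--83), 61--72.

\bibitem{chu} H. V. Chu and T. Schlumprecht, {\em Higher order Tsirelson spaces and their modified versions are isomorphic}, arXiv:2401.16491.

\bibitem{DFKO} S. J. Dilworth, V. Ferenczi, D. Kutzarova and E. Odell, {\em On strongly asymptotic $\ell_p$ spaces and minimality}, J. London Math. Soc. 75 (2007), 409--419.

\bibitem{FR} V. Ferenczi and C. Rosendal, {\em Banach spaces without minimal subspaces}, J. Funct. Anal. 257 (2009), 149--193.

\bibitem{FJ} T. Figiel and W. B. Johnson, {\em A uniformly convex Banach space which contains no $\ell_p$}, Compositio Math. 29 (1974), 179--190.

\bibitem{gillespie} T. A. Gillespie, {\em Factorization in Banach function spaces}, Indag. Math. 43 (1981), 287--300.

\bibitem{kalton92} N. J. Kalton, {\em Differentials of complex interpolation processes for K\"othe function spaces}, Trans. Amer. Math. Soc. 333 (1992), 479--529.

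\bibitem{kalton93} N. J. Kalton, {\em Calder\'on couples of rearrangement invariant spaces}, Studia Math. 106 (1993), 233--277.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, {\em On the complemented subspaces problem}, Israel J. Math. 9 (1971), 263--269.

\bibitem{LM} J. L\'opez-Abad and A. Manoussakis, {\em A classification of Tsirelson type spaces}, Canad. J. Math. 60 (2008), 1108--1148.

\bibitem{NW} C. St. J. A. Nash-Williams, {\em On well-quasi-ordering transfinite sequences}, Proc. Cambridge Philos. Soc. 61 (1965), 33--39.

\bibitem{distortion} E. Odell and T. Schlumprecht, {\em The distortion problem}, Acta Math. 173 (1994), 259--281.

\bibitem{trees} E. Odell and T. Schlumprecht, {\em Trees and branches in Banach spaces}, Trans. Amer. Math. Soc. 354 (2002), 4085--4108.

\bibitem{OTW} E. Odell, N. Tomczak-Jaegermann and R. Wagner, {\em Proximity to $\ell_1$ and distortion in asymptotic $\ell_1$ spaces}, J. Funct. Anal. 150 (1997), 101--145.

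\bibitem{rosendal} C. Rosendal, {\em Characterising subspaces of Banach spaces with a Schauder basis having the shift property}, arXiv:1106.0472.

\bibitem{tsirelson} B. S. Tsirelson, {\em Not every Banach space contains an imbedding of $\ell_p$ or $c_0$}, Functional Anal. Appl. 8 (1974), 138--141.

\bibitem{zippin} M. Zippin, {\em On perfectly homogeneous bases in Banach spaces}, Israel J. Math. 4 (1966), 265--272.

\end{thebibliography}

\end{document}
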